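\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\CC}{\mathbb{C}}\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\tG}{\widetilde{\Gamma}}\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{A characterization of Jacobian Nullwerte\\
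and Jacobi's derivative formula in arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section*{Abstract}
We use the heat equation to characterize the Jacobian Nullwerte of odd
unimodular lattices by their transformation law and the support of their
Fourier expansion. This yields a form of Jacobi's derivative formula in every
genus $g$, and settles Igusa's conjecture on the generalization of that
formula. The conjecture is true for $g\le 6$. It is false for every $g\ge 7$,
where no non-zero linear combination of Jacobian Nullwerte of odd theta
functions is a polynomial in the theta constants.

\section{Introduction}
The theta functions of genus $g$ are the series
\begin{equation}\label{e0.1}
\vartheta_m(\tau,z)=\sum_{y\in m'+2\ZZ^g} i^{\,y\cdot m''}\,q^{yy^t}\,
e^{\pi i\,y\cdot z},\qquad\text{where } q^T=e^{\frac{\pi i}{4}\tr T\tau}.
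\end{equation}
Here $\tau$ lies in the Siegel upper half-space $\HH_g$, $z\in\CC^g$, and
$m=(m',m'')$ with $m',m''\in\{0,1\}^g$. The characteristic $m$ is called even
or odd according to the parity of $m'\cdot m''$. To a sequence $M$ of $g$ odd
characteristics and a sequence $N$ of $g+2$ even ones we attach the
\emph{Jacobian Nullwert} and the product of theta constants
\begin{equation}\label{e0.2}
D(M)=\pi^{-g}\det\Big(\frac{\partial\vartheta_{m_j}}{\partial z_k}(\tau,0)\Big),
\qquad P(N)=\prod_{j=1}^{g+2}\vartheta_{n_j}(\tau,0).
\end{equation}
Both are modular forms of weight $\frac g2+1$. For $g=1$, Jacobi's derivative
formula says that $D(M)=-P(N)$, where $N$ consists of the three even
characteristics.

The problem of extending this formula to higher genus goes back to Rosenhain
and Riemann. The case $g=2$ is Rosenhain's formula. Frobenius \cite{Fr} treated
$g=3,4$. Fay \cite{Fa} treated $g=5$, and found that for $g=6$ a single
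determinant no longer suffices. We refer to \cite{I2}, \cite{I3} and \cite{GS}
for the history.

Recall that $(M,N)$ is a \emph{fundamental system} if any three $m,n,l$ of its
$2g+2$ members are azygetic, that is, an odd number of the characteristics
$m,n,l,m+n+l$ are odd. Igusa \cite{I2}--\cite{I4} studied the shape that a
generalization must have, and arrived at a conjectural formula for all $g$. For
a fundamental system $(M_0,N_0)$ it has the form
\begin{equation}\label{e0.3}
\sum_M\pm D(M)=\sum_N\pm P(N).
\end{equation}
The sums are over all $M$, respectively $N$, up to order, such that $(M,N_0)$,
respectively $(M_0,N)$, is a fundamental system. For $g\le5$ these are the
formulas just mentioned. To our knowledge, \eqref{e0.3} has been neither proved
nor disproved for any $g\ge6$.

We show that \eqref{e0.3} holds for $g=6$ and fails for all $g\ge7$. In fact we
find, in every genus, all linear combinations of the $D(M)$ that are
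polynomials in the theta constants. The answer therefore does not depend on how
the signs in \eqref{e0.3} are specified. We also prove a formula that does hold
for all $g$. Its two sides are sums over the odd unimodular lattices of ranks
$g$ and $g+2$, and \eqref{e0.3} retains only the terms of $\ZZ^g$ and
$\ZZ^{g+2}$. The first omitted lattice is $E_8\oplus\ZZ$, of rank $7+2$.

The method is taken from Kac and Wakimoto \cite{KW}. Theta functions are
characterized by analyticity, elliptic transformation laws and the heat
equation \cite{KP}. In \cite{KW} the modified mock theta functions are
characterized in the same way, by mapping an axiomatically defined space to a
space of theta functions, and modularity follows from the covariance of the
heat operator. We apply this scheme to a space of Siegel modular forms. Their
Fourier--Jacobi coefficients are the Cauchy data of solutions of the heat
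equation in one more variable. Covariance forces these solutions to be theta
functions, and this gives a descent on the Fourier coefficients.

Several ingredients have close relatives in the literature. That forms
supported on one square class are theta series is due to Vign\'eras \cite{V}
for $g=1$ (compare \cite{SS}), and, in the language of automorphic
representations, to Li \cite{L} for all $g$. What we need in addition is that
only unimodular lattices occur. The cancellation in Lemma \ref{L3.2} is the
mechanism of spinor exceptions in codimension two \cite{Kn2}. For ternary forms
it leads to unary theta series of weight $\frac32$, see \cite{SP}, and to the
Siegel--Weil formula with a character of Snitz, see \cite{G}. Lemma \ref{L3.3}
and the resulting uniqueness of the shape \eqref{e0.3} are essentially Igusa's;
we include proofs.

The paper is arranged as follows. Section 1 collects the facts about theta
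functions that we use. In Section 2 we define the space $\cF_g$ and state the
main Theorems \ref{t2.2}--\ref{t2.4}. In Section 3 they are deduced from Lemmas
\ref{L3.1}--\ref{L3.4}, which are proved in Section 4.

\section{Preliminaries on theta functions}
We begin with genus one. Let $\fh$ be the complexification of an
$\ell$-dimensional Euclidean space, with bilinear form $(\,.\,|\,.\,)$ and
orthonormal coordinates $\zeta_j$. We write $|\zeta|^2=(\zeta|\zeta)$. For
$(\omega,\zeta)\in\HH_1\times\fh$ put
\[
\ee(x)=e^{\pi i\omega|x|^2+2\pi i(x|\zeta)},\qquad
\cH=4\pi i\frac{\partial}{\partial\omega}-\sum_j\frac{\partial^2}{\partial\zeta_j^2},
\]
so that $\cH\ee(x)=0$. For $\gamma=\sm abcd\in SL_2(\ZZ)$ and
$w\in\frac12\ZZ$ let
\[
\Phi|_w\gamma\,(\omega,\zeta)=(c\omega+d)^{-w}
e^{-\frac{\pi ic|\zeta|^2}{c\omega+d}}\,
\Phi\Big(\frac{a\omega+b}{c\omega+d},\frac{\zeta}{c\omega+d}\Big).
\]
Up to sign this is a right action. Let $K$ be an even lattice of rank $\ell$ in
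the Euclidean space. For a function $f$ on $K^*/K$ put
\[
\Phi_f=\sum_{x\in K^*}f(x)\ee(x),\qquad
\hat f(\xi)=\sum_{x\in K^*/K}f(x)e^{-2\pi i(x|\xi)}.
\]

\begin{theorem}[\cite{KP}; \cite{KW}, Theorem 1.5 and its proof]\label{t1.1}
\begin{enumerate}
\item[(a)] The $\Phi_f$ are exactly the holomorphic functions $\Phi$ such that
$\cH\Phi=0$ and
\[
\Phi(\omega,\zeta+\lambda)=\Phi(\omega,\zeta)
=\ee(\lambda)\,\Phi(\omega,\zeta+\omega\lambda)\quad\text{for all }\lambda\in K.
\]
\item[(b)] If $\cH\Phi=0$, then $\cH(\Phi|_{\ell/2}\gamma)=0$ for all
$\gamma\in SL_2(\ZZ)$.
\item[(c)] For $S=\sm0{-1}10$, the function $\Phi_f|_{\ell/2}S$ is a non-zero
constant times $\Phi_{\hat f}$.
\end{enumerate}
\end{theorem}

We turn to genus $g$. Let $\tG$ be the metaplectic double cover of
$Sp_{2g}(\ZZ)$. Its action of weight $\frac g2+1$ on functions on $\HH_g$ is
written $F\mapsto F|\gamma$. The coefficient of $q^T$ in $F$ is denoted by
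$F[T]$. The normal subgroup $\Gamma_g(4,8)$ of $Sp_{2g}(\ZZ)$ consists of the
matrices congruent to $I$ modulo $4$ whose two off-diagonal blocks have
diagonal entries divisible by $8$.

We identify a characteristic $m$ with the quadratic form
\[
Q_m(v)=v'\cdot v''+m'\cdot v'+m''\cdot v'',\qquad v=(v',v'')\in\FF_2^{2g}.
\]
These are all the quadratic forms with polarization
$\langle v,w\rangle=v'\cdot w''+v''\cdot w'$, and the parity of $m$ is the Arf
invariant of $Q_m$.

Let $\cS_n$ be the space of complex functions on $n\times g$ matrices over
$\ZZ/4\ZZ$, so that $\cS_n=\cS_1^{\otimes n}$. Put $\beta_m(y)=i^{\,y\cdot m''}$
if $y\equiv m'\bmod2$, and $\beta_m(y)=0$ otherwise. The $\beta_m$ form a basis
of $\cS_1$.

Let $\cG_n$ be a set of representatives of the classes of positive definite odd
unimodular lattices of rank $n$. These classes form one genus \cite[\S106]{O},
and by \cite{Kn1}
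\begin{equation}\label{e1.1}
\cG_n=\{\ZZ^n\}\ \text{ for } n\le8,\qquad \cG_9=\{\ZZ^9,\,E_8\oplus\ZZ\}.
\end{equation}
Write $L_p=L\otimes\ZZ_p$. A \emph{frame} of $L$ is an isometry
$\sigma:L_2\to\ZZ_2^n$. We fix a frame for every $L\in\cG_n$, taking the
identity for $\ZZ^n$. For $Y\in L^g$ let $T(Y)$ be the Gram matrix of $Y$, and
regard $\sigma Y$ as an $n\times g$ matrix. If $n=g$, then $\det\sigma Y$ is an
integer whose square is $\det T(Y)$. Define
\begin{equation}\label{e1.2}
\begin{aligned}
\Theta_{L,\psi}&=\sum_{Y\in L^g}\psi(\sigma Y)\,q^{T(Y)}
&&(L\in\cG_{g+2},\ \psi\in\cS_{g+2}),\\
\Delta_{L,\phi}&=\sum_{Y\in L^g}\phi(\sigma Y)\det(\sigma Y)\,q^{T(Y)}
&&(L\in\cG_g,\ \phi\in\cS_g).
\end{aligned}
\end{equation}
We call the $\Delta_{L,\phi}$ the Jacobian Nullwerte of $L$.

\begin{example}\label{x1.2}
Let $\beta_M$ and $\beta_N$ be the tensor products of the $\beta_m$ over the
members of $M$ and $N$. Then $P(N)=\Theta_{\ZZ^{g+2},\beta_N}$ and
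$D(M)=i^g\Delta_{\ZZ^g,\beta_M}$. The series on the right vanish if some
characteristic has the wrong parity. The Fourier coefficients of $P(N)$ and
$D(M)$ are real.
\end{example}

\begin{theorem}\label{t1.3}
There is an action of $\tG$ on $\cS_1$, and hence on every $\cS_n$, with the
following properties.
\begin{enumerate}
\item[(a)] Up to roots of unity, $\tG$ permutes the $\beta_m$ through the
natural action of its quotient $Sp_{2g}(\FF_2)$ on the forms $Q_m$. Every
element lying over $\Gamma_g(4,8)$ acts on $\cS_1$ as a scalar $\pm1$.
\item[(b)] The maps $\psi\mapsto\Theta_{L,\psi}$ and
$\phi\mapsto\Delta_{L,\phi}$ are $\tG$-equivariant for every $L$. The action on
$\cS_n$ commutes with that of $O_n(\ZZ_2)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The action on $\cS_1$ is given by the transformation law of the functions
\eqref{e0.1}, and (a) is part of that law \cite[Chapter V]{I1}. For (b) it is
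enough to consider generators. The translation $\tau\mapsto\tau+B$ multiplies a
function of the matrix $X$ by $e^{\frac{\pi i}4\tr BX^tX}$. Since $L$ is
unimodular, Poisson summation shows that $\tau\mapsto-\tau^{-1}$ acts as the
Fourier transform for the pairing $i^{\tr X^tX'}$, up to a constant independent
of $L$. The factor $\det$ is pluriharmonic and raises the weight by $1$. These
operators commute with $O_n(\ZZ_2)$, do not depend on $L$, and are tensor powers
of the operators for $n=1$.
\end{proof}

\section{Jacobian Nullwerte and the derivative formula}
Let $\cT$ be the set of positive definite integral symmetric $g\times g$
matrices $T$ such that
\begin{equation}\label{e2.1}
T\equiv I \bmod 4,\qquad T_{jj}\equiv1\bmod 8\ \text{ for all } j.
\end{equation}
Denote by $\cF_g$ the space of holomorphic functions $F$ on $\HH_g$ with the
following three properties:
\begin{enumerate}
\item[(F1)] $F(\tau)/\vartheta_0(\tau,0)^{g+2}$ is invariant under
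$\Gamma_g(4,8)$;
\item[(F2)] $F=\sum_{T\in\cT}F[T]\,q^T$;
\item[(F3)] $F[T]=0$ unless $\det T$ is a perfect square.
\end{enumerate}
By Theorem \ref{t1.3}, all the series \eqref{e1.2} satisfy (F1). Condition (F3)
is the one that will produce solutions of the heat equation.

The signs in the derivative formula come from the spinor norm $\mathrm{sn}$,
normalized so that the reflection $r_v$ has spinor norm $|v|^2$. For
$h\in O_n(\QQ_p)$ let $\chi_p(h)$ be the Hilbert symbol $(-1,\mathrm{sn}\,h)_p$.
For odd $p$ the spinor norms of $O_n(\ZZ_p)$ are units \cite[\S92]{O}, and those
of $O_n(\QQ)$ are positive. Hence, by Hilbert reciprocity,
\begin{equation}\label{e2.2}
\chi_p=1\ \text{ on } O_n(\ZZ_p)\ \text{ for odd } p,\qquad
\prod_p\chi_p=1\ \text{ on } O_n(\QQ).
\end{equation}
From now on $n$ is $g$ or $g+2$, and $X_0$ is the $n\times g$ matrix with
columns $e_1,\dots,e_g$.

\begin{lemma}\label{L2.1}
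Let $X$ be an $n\times g$ matrix over $\ZZ_2$. Then $X^tX$ satisfies
\eqref{e2.1} if and only if $X\equiv hX_0\bmod4$ for some $h\in O_n(\ZZ_2)$. In
this case $\chi_2(h)$ depends only on $X\bmod 4$.
\end{lemma}

\begin{proof}
The ``if'' part is clear. Conversely, assume \eqref{e2.1}. A $2$-adic integer
congruent to $1$ modulo $8$ has a square root congruent to $1$ modulo $4$. So
the Gram--Schmidt process makes the columns of $X$ orthonormal without changing
$X\bmod4$. If $n=g+2$, their orthogonal complement is a unimodular lattice,
which spans a space isometric to $\QQ_2^2$ by Witt's theorem. It is odd, since
even binary unimodular lattices have determinant $3$ modulo $4$. It is thus of
the form $\langle a,a\rangle$, where the unit $a$ is a sum of two squares in
$\QQ_2$. Then $a\equiv1\bmod4$, so $a$ is a sum of two squares in $\ZZ_2$, and
$\langle a,a\rangle\cong\ZZ_2^2$. This gives $h$.

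It remains to show that $hX_0\equiv X_0\bmod4$ implies $\chi_2(h)=1$. Put
$v=\frac12(he_1+e_1)$. Then $v\equiv e_1\bmod2$, so $|v|^2\equiv1\bmod4$ and
$r_v\equiv r_{e_1}\bmod4$. The element $r_{e_1}r_vh$ fixes $e_1$, is congruent
to $h$ modulo $4$, and has the same value of $\chi_2$. Repeating this step, we
may assume that $h$ fixes $e_1,\dots,e_g$. Then $\mathrm{sn}\,h$ is a product of
sums of two squares, so $\chi_2(h)=1$.
\end{proof}

Define $\psi_0\in\cS_{g+2}$ and $\phi_0\in\cS_g$ by
\[
\psi_0(hX_0)=\chi_2(h),\qquad\phi_0(hX_0)=\chi_2(h)\det h
\qquad(h\in O_n(\ZZ_2)),
\]
and let them be zero on all other matrices.

Let $L$ be a positive definite odd unimodular lattice of rank $n$ with a frame
$\sigma_2$. Choose isometries $\sigma_0:L\otimes\QQ\to\QQ^n$ and, for odd $p$,
$\sigma_p:L_p\to\ZZ_p^n$. The \emph{sign} of the frame is
$\prod_p\chi_p(\sigma_p\sigma_0^{-1})$. By \eqref{e2.2}, almost all factors are
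$1$ and the product is independent of the choices. The identity frame of
$\ZZ^n$ has sign $+1$, and composing a frame with $r_{e_1+e_2+e_3}$ changes its
sign. So we may and do assume that the frames fixed in Section 1 have sign
$+1$.

For $Y\in L^g$ with $T(Y)\in\cT$, let $\eps(L,Y)$ be the sign of any frame that
takes $Y$ to $X_0$ modulo $4$. By Lemma \ref{L2.1} this is well defined, and it
depends only on the isomorphism class of the pair $(L,Y)$. Then
\begin{equation}\label{e2.3}
\begin{aligned}
\Theta_L&:=\Theta_{L,\psi_0}=\sum_{T(Y)\in\cT}\eps(L,Y)\,q^{T(Y)}
&&(L\in\cG_{g+2}),\\
\Delta_L&:=\Delta_{L,\phi_0}=\sum_{T(Y)\in\cT}\eps(L,Y)\,d(Y)\,q^{T(Y)}
&&(L\in\cG_g),
\end{aligned}
\end{equation}
where $d(Y)$ is the square root of $\det T(Y)$ that is congruent to $1$ modulo
$4$.

We can now state our three main theorems.

\begin{theorem}\label{t2.2}
A function $F\in\cF_g$ is determined by its coefficients $F[T]$ with
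$\det T=1$. The space $\cF_g$ is spanned by the Jacobian Nullwerte
$\Delta_{L,\phi}$, where $L\in\cG_g$ and $\phi$ is supported on the reduction
of $O_g(\ZZ_2)$ modulo $4$.
\end{theorem}

\begin{theorem}\label{t2.3}
For every $g\ge1$,
\begin{equation}\label{e2.4}
\sum_{L\in\cG_g}\frac{\Delta_L}{|O(L)|}
=8\sum_{L\in\cG_{g+2}}\frac{\Theta_L}{|O(L)|}.
\end{equation}
\end{theorem}

\begin{theorem}\label{t2.4}
Let $\cD_g$ be the linear span of all the functions $D(M)$.
\begin{enumerate}
\item[(a)] Let $g\le6$. For every fundamental system there is a choice of signs
for which \eqref{e0.3} holds. The resulting non-zero functions span the space
of all elements of $\cD_g$ that are polynomials in the theta constants
$\vartheta_m(\tau,0)$.
\item[(b)] Let $g\ge7$. No non-zero element of $\cD_g$ is a polynomial in the
theta constants, and \eqref{e0.3} is false for every fundamental system and
every choice of signs.
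\end{enumerate}
\end{theorem}

\begin{example}\label{x2.5}
Let $g=1$. A vector $y\in\ZZ^3$ with $|y|^2\equiv1\bmod8$ has one odd
coordinate. The other two are both $0$ or both $2$ modulo $4$, and
$\eps(\ZZ^3,y)$ is $+1$ or $-1$ accordingly. It follows that
$\Theta_{\ZZ^3}=3\vartheta_{00}\vartheta_{01}\vartheta_{10}$, while
$\Delta_\ZZ=-\pi^{-1}\vartheta_{11}'$. Since $|O(\ZZ)|=2$ and $|O(\ZZ^3)|=48$,
formula \eqref{e2.4} is Jacobi's formula.
\end{example}

\begin{remark}\label{r2.6}
By \eqref{e1.1} and Theorem \ref{t2.2}, $\cF_g\subset\cD_g$ for $g\le8$. For
$g=7$, formula \eqref{e2.4} expresses an element of $\cD_7$ as a polynomial in
the theta constants plus a multiple of $\Theta_{E_8\oplus\ZZ}$. By Theorem
\ref{t2.4}(b), this last series is not such a polynomial.
\end{remark}

\section{Proof of Theorems \ref{t2.2}--\ref{t2.4}}
For a sequence $M$ of characteristics and $v\in\FF_2^{2g}$, let
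$\nu_M(v)\in\ZZ/4\ZZ$ be the number of members $m$ of $M$ with $Q_m(v)=1$. The
theorems rest on four lemmas, whose proofs are postponed to Section 4.

\begin{lemma}\label{L3.1}
Let $F$ be a holomorphic function on $\HH_g$ satisfying (F1). Suppose that
$F=\sum F[T]q^T$, where $T$ runs over positive definite integral matrices whose
determinant is the square of an odd integer greater than $1$. Then $F=0$.
\end{lemma}

\begin{lemma}\label{L3.2}
The right-hand side of \eqref{e2.4} satisfies (F3).
\end{lemma}

\begin{lemma}\label{L3.3}
\begin{enumerate}
\item[(a)] Sequences $M$ and $N$ of $g$ and $g+2$ characteristics form a
fundamental system if and only if $\nu_M=\nu_N$. The fundamental systems form
one orbit of $Sp_{2g}(\FF_2)$.
\item[(b)] For every fundamental system $(M_0,N_0)$ there is $\gamma\in\tG$
with the following property. If $\nu_M=\nu_{M_0}$, then $(D(M)|\gamma)[I]$ has
absolute value $2^g$ when $M=M_0$ up to order, and is zero otherwise. The same
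holds with $P,N,N_0$ in place of $D,M,M_0$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{L3.4}
For $g\ge7$ there is $T\in\cT$ with $\det T=17$ and
$\Theta_{\ZZ^{g+2}}[T]\ne0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t2.2}]
The first claim is Lemma \ref{L3.1}, applied to a difference of two functions.
The $\Delta_{L,\phi}$ in the second claim lie in $\cF_g$ by Theorem \ref{t1.3}
and Lemma \ref{L2.1}.

Conversely, let $F\in\cF_g$ and $L\in\cG_g$. If two bases of $L$ are congruent
modulo $4$, they differ by a matrix $U\equiv I\bmod4$. Then $\det U=1$, and
$F[U^tTU]=F[T]$ by (F1). So we can define $\phi_L\in\cS_g$ by
\[
\phi_L(\sigma Y)=F[T(Y)]\,\det(\sigma Y)/|O(L)|\quad\text{for bases $Y$ of $L$},
\]
and by zero elsewhere. It has the required support by (F2) and Lemma
\ref{L2.1}. A matrix $T\in\cT$ with $\det T=1$ is the Gram matrix of a basis of
exactly one $L\in\cG_g$, and there are $|O(L)|$ such bases. Hence $F$ and
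$\sum_L\Delta_{L,\phi_L}$ have the same coefficients at these $T$, and they are
equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2.3}]
By Lemma \ref{L3.2} both sides lie in $\cF_g$. So it suffices to compare the
coefficients of $q^T$ for $T\in\cT$ with $\det T=1$. For any $T\in\cT$,
counting orbits gives
\begin{equation}\label{e3.1}
\sum_{L\in\cG_{g+2}}\frac{\Theta_L[T]}{|O(L)|}
=\sum_{(L,Y)}\frac{\eps(L,Y)}{|\mathrm{Aut}(L,Y)|},
\end{equation}
where the sum is over isomorphism classes of pairs with $T(Y)=T$. If
$\det T=1$, then $Y$ spans an odd unimodular lattice $L'$, and
$L=L'\oplus\ZZ^2$. There is thus one class, with $|O(\ZZ^2)|=8$ automorphisms,
and $\eps(L,Y)=\eps(L',Y)$. So the coefficient on the right of \eqref{e2.4} is
$\eps(L',Y)$. On the left, the only class is $(L',Y)$. Its automorphism group
is trivial and $d(Y)=1$, so the coefficient is the same.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2.4}]
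Modular forms of different weights are linearly independent. Hence the space
$\mathcal I$ of elements of $\cD_g$ that are polynomials in the theta constants
is the intersection of $\cD_g$ with the span of the $P(N)$. It is
$\tG$-invariant.

The translation $\tau\mapsto\tau+2e_1e_1^t$ multiplies $\beta_m$ by $i$ if
$Q_m(e_1,0)=1$, and fixes it otherwise. By Theorem \ref{t1.3}(a), its
conjugates do the same with $(e_1,0)$ replaced by an arbitrary $v\ne0$. Let $H$
be the group generated by these conjugates. It acts on each $\cS_n$ through a
finite abelian group. The tensor $\beta_M$ is an eigenvector of $H$, and giving
its character is the same as giving $\nu_M$. So $\mathcal I$ is spanned by
functions that can be written in both of the forms
\begin{equation}\label{e3.2}
F_1=\sum_{\nu_M=\nu}c_MD(M),\qquad F_2=\sum_{\nu_N=\nu}d_NP(N)
\end{equation}
for one $\nu$, with $M$ and $N$ taken up to order. If $F_1$ and $F_2$ are both
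non-zero, then $\nu$ comes from a fundamental system by Lemma \ref{L3.3}(a). We
call such $\nu$ \emph{fundamental}. They form one orbit, and for them the
ranges of summation in \eqref{e3.2} are those in \eqref{e0.3}.

For fundamental $\nu$, call the pair \eqref{e3.2} \emph{balanced} if
$(F_1|\gamma)[I]=(F_2|\gamma)[I]$ for all $\gamma\in\tG$. This holds in
particular if $F_1=F_2$. Every $(M,N)$ occurring in \eqref{e3.2} is a
fundamental system. So Lemma \ref{L3.3}(b) gives, for a balanced pair,
\begin{equation}\label{e3.3}
|c_M|=|d_N|\quad\text{for all $M$ and $N$.}
\end{equation}
Hence the balanced pairs with given $\nu$ form a space of dimension at most
one. Lemma \ref{L3.3}(b) also shows that the $D(M)$ in \eqref{e3.2} are
linearly independent.

We next construct a non-zero balanced pair. Let $\mathcal R$ be the
$\tG$-submodule of $\cS_g\oplus\cS_{g+2}$ generated by $(\phi_0,\psi_0)$. By
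Theorems \ref{t1.3}(b) and \ref{t2.3}, every $(\phi,\psi)\in\mathcal R$
satisfies
\begin{equation}\label{e3.4}
\sum_L\frac{\Delta_{L,\phi}}{|O(L)|}=8\sum_L\frac{\Theta_{L,\psi}}{|O(L)|},
\qquad \psi(hX)=\chi_2(h)\psi(X)\ \text{ for } h\in O_{g+2}(\ZZ_2).
\end{equation}
Decompose $(\phi_0,\psi_0)$ into eigenvectors of $H$. They lie in $\mathcal R$,
and one of them, say $(\phi_1,\psi_1)$, has $\psi_1(X_0)\ne0$. Put
\[
F_1^\circ=\frac{\Delta_{\ZZ^g,\phi_1}}{|O(\ZZ^g)|},\qquad
F_2^\circ=\frac{8\,\Theta_{\ZZ^{g+2},\psi_1}}{|O(\ZZ^{g+2})|}.
\]
By Example \ref{x1.2} this pair has the form \eqref{e3.2}. By Lemma \ref{L2.1}
and the second equation in \eqref{e3.4},
\begin{equation}\label{e3.5}
\Theta_{\ZZ^{g+2},\psi_1}[T]=\psi_1(X_0)\,\Theta_{\ZZ^{g+2}}[T]
\quad\text{for } T\in\cT.
\end{equation}
By \eqref{e3.1} with $T=I$, we get $F_2^\circ[I]=\psi_1(X_0)\ne0$.

A lattice in $\cG_g$ or $\cG_{g+2}$ that contains $g$ orthonormal vectors is
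$\ZZ^g$ or $\ZZ^{g+2}$. So we may compare the coefficients of $q^I$ in
\eqref{e3.4} for the $\tG$-translates of $(\phi_1,\psi_1)$, and obtain
$(F_1^\circ|\gamma)[I]=(F_2^\circ|\gamma)[I]$ for all $\gamma$. Thus
$(F_1^\circ,F_2^\circ)$ is a non-zero balanced pair. Every balanced pair is
therefore a multiple of one of its $\tG$-translates.

(a) If $g\le6$, then $F_1^\circ=F_2^\circ$ by \eqref{e1.1} and \eqref{e3.4}.
Hence for each fundamental $\nu$ there is a non-zero identity $F_1=F_2$, unique
up to a factor. Normalize it so that one coefficient is $1$. The $D(M)$ and
$P(N)$ have real Fourier coefficients, so by uniqueness all $c_M$ and $d_N$ are
real. By \eqref{e3.3} they are $\pm1$. This is \eqref{e0.3}, and we have seen
that these functions span $\mathcal I$.

(b) Let $g\ge7$, and suppose that $\mathcal I\ne0$. Then there is a non-zero
balanced pair with $F_1=F_2$, so $F_1^\circ=F_2^\circ$. The Fourier
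coefficients of $F_1^\circ$ vanish at matrices of non-square determinant. By
\eqref{e3.5} and Lemma \ref{L3.4}, those of $F_2^\circ$ do not all vanish
there. This contradiction shows that $\mathcal I=0$. The left-hand side of
\eqref{e0.3} is non-zero for every choice of signs, so \eqref{e0.3} is false.
\end{proof}

\section{Proof of Lemmas \ref{L3.1}--\ref{L3.4}}
Lemma \ref{L3.1} will follow from the next two lemmas. Let $F$ be as in Lemma
\ref{L3.1}. Fix a positive definite integral matrix $T_0$ of size $g-1$, and
put $\delta=\det T_0$ (so $\delta=1$ if $g=1$). On
$\fh=\CC^{g-1}\oplus\CC$ use the form
\[
|(z,u)|^2=\tfrac14(z^tT_0z+\delta u^2).
\]
Then $\Lambda=4\ZZ^g$ is an even lattice. Its dual consists of the vectors
$x=[r,k]$, with $r\in\ZZ^{g-1}$ and $k\in\ZZ$, defined by
$(x|(z,u))=\frac14(r\cdot z+ku)$. We have $4|x|^2=r^tT_0^{-1}r+k^2/\delta$.
Hence the matrix
\[
T_x=\begin{pmatrix}T_0&r\\ r^t&4|x|^2\end{pmatrix}
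\]
has determinant $k^2$. Put $f(x)=F[T_x]/k$ if $k\ne0$, and $f(x)=0$ if $k=0$.
Here $F[T_x]=0$ if $T_x$ is not integral. Let
\[
\Phi=\sum_{x\in\Lambda^*}f(x)\ee(x).
\]

\begin{lemma}\label{L4.1}
The series $\Phi$ converges, and $\Phi|_{g/2}\gamma=\pm\Phi$ for all
$\gamma\in\Gamma_1(4,8)$. The function $f$ is periodic modulo $8\Lambda$.
\end{lemma}

\begin{proof}
Consider the Fourier--Jacobi coefficient of $F$ of index $T_0$,
\[
\varphi(\omega,z)=\sum_{r,s}F\Big[\sm{T_0}r{r^t}s\Big]
e^{\frac{\pi i}4(s\omega+2r\cdot z)}.
\]
It converges absolutely and locally uniformly on $\HH_1\times\CC^{g-1}$. By the
hypothesis on the support of $F$, every non-zero term comes from exactly two
vectors $[r,\pm k]$. Since $k^2\le\delta s$, the series $\Phi$ also converges
to a holomorphic function. By construction,
\begin{equation}\label{e4.1}
\cH\Phi=0,\qquad\Phi \text{ is odd in } u,\qquad
\frac{\partial\Phi}{\partial u}\Big|_{u=0}=\pi i\,\varphi.
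\end{equation}

Embed $SL_2$ in $Sp_{2g}$ along the last coordinate. For
$\gamma\in\Gamma_1(4,8)$, property (F1) gives
$\varphi|_{g/2+1}\gamma=\kappa\varphi$ with $\kappa=\pm1$. Put
$\Psi=\Phi|_{g/2}\gamma-\kappa\Phi$. Then $\Psi$ is odd in $u$, and its first
derivative in $u$ at $u=0$ is $\pi i(\varphi|_{g/2+1}\gamma-\kappa\varphi)=0$.
By Theorem \ref{t1.1}(b), $\cH\Psi=0$. This equation expresses
$\partial_u^2\Psi$ through derivatives in $\omega$ and $z$. So all Taylor
coefficients of $\Psi$ in $u$ vanish, and $\Psi=0$.

Now take $\gamma=\sm1081$, and replace $\zeta$ by $\zeta+(8\omega+1)\lambda$,
with $\lambda\in\Lambda$, in the identity $\Phi|_{g/2}\gamma=\kappa\Phi$. Since
$\Phi$ is $\Lambda$-periodic, we obtain
$\ee(8\lambda)\Phi(\omega,\zeta+8\omega\lambda)=\Phi(\omega,\zeta)$. By Theorem
\ref{t1.1}(a), $\Phi$ is a theta function for the lattice $8\Lambda$.
\end{proof}

Write $\ZZ_{(p)}$ for the ring of $p$-integral rational numbers, and $v_p$ for
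the $p$-adic valuation.

\begin{lemma}\label{L4.2}
Suppose that $f(x_0)\ne0$ for some $x_0=[r_0,k_0]$ with $k_0>0$, and that
$\delta/k_0^2\notin\ZZ_{(p)}$ for an odd prime $p$. Then $f([r,k])\ne0$ for
some $[r,k]$ with $0<|k|<k_0$.
\end{lemma}

\begin{proof}
Let $K=8k_0\Lambda$, $A=K^*/K$ and $\mu=32k_0\delta$. Extend $f$ by zero to
$K^*$, so that $\Phi=\Phi_f$. The lattice $K$ contains $[0,\mu]$, and the
$k$-coordinate of each of its vectors is divisible by $\mu$. Every prime factor
of $|A|$ divides $\mu$. Put $j=v_p(k_0)$; then $j\ge1$.

\smallskip
\emph{Step 1. If $a\equiv1\bmod4$ is prime to $\mu$, the support of $f$ is
stable under multiplication by $a$.}
Put $c=2|A|$. Choose $d$ with $ad\equiv1\bmod8c$, and let $b=(ad-1)/c$. Then
$\gamma=\sm abcd\in\Gamma_1(4,8)$. For $\xi\in K^*$ we have $c\xi\in K$,
$c|\xi|^2\in2\ZZ$ and
\[
\frac{\xi}{c\omega+d}=a\xi-c\xi\,\frac{a\omega+b}{c\omega+d}.
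\]
Let $\theta_x=\sum_{y\in x+K}\ee(y)$. The last formula and the elliptic laws of
Theorem \ref{t1.1}(a) show that the shift $\zeta\mapsto\zeta+\xi$ multiplies
$\theta_x|_{g/2}\gamma$ by $e^{2\pi ia(x|\xi)}$. It multiplies $\theta_{ax}$ by
the same factor. Comparing the eigencomponents for these shifts in
$\Phi|_{g/2}\gamma=\pm\Phi$, we get
$f(x)\,\theta_x|_{g/2}\gamma=\pm f(ax)\,\theta_{ax}$. This proves the claim.

\smallskip
\emph{Step 2. Let $A=A_p\oplus A'$, where $A_p$ is the $p$-primary part. There
is $x_1=[r_1,k_1]$ with $f(x_1)\ne0$, $x_1-x_0\in A_p$ and $v_p(k_1)<j$.}
We have $\sm1081S=S\sm1{-8}01$. By Lemma \ref{L4.1} and Theorem \ref{t1.1}(c),
$\Phi_{\hat f}$ is therefore invariant up to sign under
$\omega\mapsto\omega-8$. Hence $8|\xi|^2\in\ZZ$ on the support of $\hat f$.

Let $f'$ be the product of $f$ with the indicator function of $x_0+A_p$. Then
$\hat f'\ne0$ is a linear combination of translates of $\hat f$ by elements of
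$A'$. These translations preserve $|\xi|^2$ modulo $\ZZ_{(p)}$. So
$|\xi|^2\in\ZZ_{(p)}$ on the support of $\hat f'$.

Suppose that $p^j$ divides $k$ on the whole support of $f'$. The vector $w$
with coordinates $(z,u)=(0,4/p^j)$ lies in $K^*$, and $([r,k]|w)=k/p^j$. So
$\hat f'$ is invariant under translation by $w$. For $\xi$ in its support,
\[
8\delta/p^{2j}=2|w|^2=|\xi+w|^2+|\xi-w|^2-2|\xi|^2\in\ZZ_{(p)},
\]
contrary to the hypothesis. This proves the claim.

\smallskip
\emph{Step 3.} Write $\mu=\mu_p\mu'$, where $\mu_p$ is a power of $p$ and
$p\nmid\mu'$. Since $x_1-x_0\in A_p$, we have $k_1\equiv k_0\bmod\mu'$. Let
$t=\pm p^{\,j-v_p(k_1)}$, with the sign chosen so that $t\equiv1\bmod4$. Put
$k=k_0/t$. Then $k$ is an integer, $0<|k|<k_0$, and $v_p(k)=v_p(k_1)$. Choose
an integer $a$ prime to $p$ such that
\[
at\equiv1\bmod\mu',\qquad ak_1\equiv k\bmod\mu_p.
\]
Then $a$ is prime to $\mu$, $a\equiv1\bmod4$, and $ak_1\equiv k\bmod\mu$. By
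Step 1, $f([ar_1,k])=f(ax_1)\ne0$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{L3.1}}]
Suppose that $F\ne0$. Among the $T$ with $F[T]\ne0$, choose one whose
determinant $k_0^2$ is minimal, with $k_0>0$. Since $k_0>1$ is odd, some entry
of $T^{-1}$ is not in $\ZZ_{(p)}$ for an odd prime $p$. So
$y^tT^{-1}y\notin\ZZ_{(p)}$ for one of the primitive vectors $y=e_i$ or
$y=e_i+e_l$, $i\ne l$. The hypotheses on $F$ are preserved by the substitutions
$\tau\mapsto U\tau U^t$, $U\in GL_g(\ZZ)$. We may therefore assume that
$y=e_g$.

Let $T_0$ be the upper left block of $T$. Then $T=T_{x_0}$ for some
$x_0=[r_0,k_0]$, and $\delta/k_0^2=(T^{-1})_{gg}\notin\ZZ_{(p)}$. Lemma
\ref{L4.2} gives $x$ with $F[T_x]\ne0$ and $\det T_x<k_0^2$, a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{L3.2}}]
Let $T\in\cT$ have non-square determinant. We may assume that the sum
\eqref{e3.1} is not empty. Fix $Y\in(\QQ^{g+2})^g$ with Gram matrix $T$, and
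let $B$ be its orthogonal complement, a binary space of determinant $\det T$.
Let $\mathcal X$ be the set of odd unimodular lattices of full rank in
$\QQ^{g+2}$ that contain $Y$. By Witt's theorem, the classes in \eqref{e3.1}
are the orbits of $O(B)$ on $\mathcal X$. Hence \eqref{e3.1} equals
\begin{equation}\label{e4.2}
\frac12\sum_{L\in\mathcal X/SO(B)}\frac{\eps(L,Y)}{|\mathrm{Stab}_{SO(B)}(L)|}.
\end{equation}

Since $\det T$ is positive and not a square, Dirichlet's theorem gives a prime
$p\equiv3\bmod4$ modulo which $\det T$ is a non-residue. Then $-\det T$ is a
square in $\QQ_p$, so $B\otimes\QQ_p$ is a hyperbolic plane. Let $h$ act on its
two isotropic lines by $p$ and $p^{-1}$, and let it fix $Y$. The spinor norm of
$h$ is $p$, so $\chi_p(h)=-1$.

Replace $L_p$ by $hL_p$, leaving the other completions of $L$ unchanged. This
defines a bijection of $\mathcal X$. It commutes with $SO(B)$, because
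$SO(B\otimes\QQ_p)$ is abelian, and it multiplies $\eps(L,Y)$ by
$\chi_p(h)=-1$. So the sum \eqref{e4.2} is equal to its negative.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{L3.3}}]
(a) Let $a_1,\dots,a_g,b_1,\dots,b_{g+2}$ be the standard basis of
$\FF_2^{2g+2}$, and let $\one$ be the sum of its members. Let $W$ be the
subspace of vectors of even weight. The dot product makes $W/\one$ a symplectic
space of dimension $2g$. Let $\rho(x)\in\ZZ/4\ZZ$ be the weight of $x$ on the
$a_j$ minus its weight on the $b_j$. Then
\[
\rho(x+y)=\rho(x)+\rho(y)+2\,x\cdot y,\qquad\rho(\one)=2.
\]
So each class in $W/\one$ has exactly one representative with $\rho=0$.

Given $M$ and $N$, put $x(v)=\sum Q_{m_j}(v)a_j+\sum Q_{n_j}(v)b_j$. Then
\[
x(v)+x(w)=x(v+w)+\langle v,w\rangle\one.
\]
The equality $\nu_M=\nu_N$ means that $\rho(x(v))=0$ for all $v$. If it holds,
applying $\rho$ to the displayed identity gives
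$x(v)\cdot x(w)=\langle v,w\rangle$. So $x$ induces a symplectic isomorphism
$\FF_2^{2g}\to W/\one$. Conversely, lift such an isomorphism to vectors with
$\rho=0$. The lift satisfies the displayed identity, so its coordinates are
forms $Q_m$. Hence the pairs with $\nu_M=\nu_N$ form one orbit of
$Sp_{2g}(\FF_2)$.

By Witt's theorem we can arrange that $x(e_j,0)=a_j+b_j$ for $j\le g$. This
means that
\begin{equation}\label{e4.3}
m_j'=n_j'=e_j\quad(j\le g),\qquad n_{g+1}'=n_{g+2}'=0.
\end{equation}
For any pair with $\nu_M=\nu_N$ that satisfies \eqref{e4.3}, the equality
$x(v)\cdot x(e_j,0)=\langle v,(e_j,0)\rangle$ reads
\begin{equation}\label{e4.4}
Q_{m_j}(v)+Q_{n_j}(v)=v_j''\qquad(j\le g).
\end{equation}
Thus $m_j$ and $n_j$ have opposite parities. The characteristic $n_{g+1}$ is
even. Reordering $N$ keeps the pair in the same orbit, so all $n_j$ are even
and all $m_j$ are odd.

For characteristics $m,n$, write $Q_m+Q_n=\langle\,\cdot\,,v_{mn}\rangle$. The
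parities of $m$ and $n$ differ by $Q_m(v_{mn})$. It follows that $m,n,l$ are
azygetic if and only if $\langle v_{mn},v_{ml}\rangle=1$. For two members of
our pair, $v_{mn}$ corresponds in $W/\one$ to the sum of the two basis vectors.
So any three members are azygetic, and $(M,N)$ is a fundamental system.

It remains to see that all fundamental systems are conjugate. Fix the first
member $m$ of a system. The vectors $v_{mn}$ for the next $2g$ members have
pairwise products $1$, so they form a basis. The last $v_{mn}$ is determined by
its products with this basis. The form $Q_m$ is determined by its values on the
basis, and these are prescribed by the parities. So the symplectic map that
matches the bases of two systems matches the systems.

(b) By (a) and Theorem \ref{t1.3}(a), we may assume that $(M_0,N_0)$ satisfies
\eqref{e4.3}, and take $\gamma=1$. In an integral matrix $Y$ with $Y^tY=I$,
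each of $e_1,\dots,e_g$ occurs once as a row, up to sign, and the other rows
are zero. So $D(M)[I]=0$ unless $M$ can be reordered to satisfy \eqref{e4.3}.
In that case $2^g$ matrices $Y$ contribute, and the coefficient has absolute
value $2^g$. The same is true for $P(N)[I]$.

Suppose that $M$ satisfies \eqref{e4.3} and $\nu_M=\nu_{M_0}$. Then
\eqref{e4.4}, applied to $(M,N_0)$, gives $M=M_0$. Suppose next that $N$
satisfies \eqref{e4.3} and $\nu_N=\nu_{N_0}$. Then \eqref{e4.4}, applied to
$(M_0,N)$, determines $n_1,\dots,n_g$. The values $\nu_N(0,v'')$ now determine
the function $(-1)^{n_{g+1}''\cdot v''}+(-1)^{n_{g+2}''\cdot v''}$, and hence
the set $\{n_{g+1},n_{g+2}\}$. So $N=N_0$ up to order.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{L3.4}}]
First let $g=7$ and $L=E_8\oplus\ZZ e$, where $|e|^2=1$. In the usual
coordinates of $E_8$, put
\[
b_1=(1,-1,0,0,0,0,0,0),\qquad b_2=(2,1,1,1,1,0,0,0)+e.
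\]
These vectors span a lattice $B$ with Gram matrix $\sm2119$. Its determinant
$17$ is squarefree, so $B$ is primitive in $L$, and $C=B^\perp$ has rank $7$
and determinant $17$.

We have $B_2\cong\langle9,17/9\rangle\cong\ZZ_2^2$, so
$C\otimes\QQ_2\cong\QQ_2^7$ by Witt's theorem. The unimodular lattice $C_2$ has
odd rank, so it is odd. Hence $C_2\cong\ZZ_2^7$ by \cite[93:16]{O}. The map
$GL_7(\ZZ)\to GL_7(\ZZ/4\ZZ)$ is onto, so $C$ has a basis whose Gram matrix $T$
lies in $\cT$.

Let $Y\in L^7$ be any sequence with $T(Y)=T$. It spans a primitive copy of $C$.
Its orthogonal complement $B'$ has determinant $17$, and
$B'\otimes\QQ_2\cong\QQ_2^2$. The positive definite binary lattices of
determinant $17$ are
\[
\begin{pmatrix}1&0\\0&17\end{pmatrix},\qquad
\begin{pmatrix}2&1\\1&9\end{pmatrix},\qquad
\begin{pmatrix}3&1\\1&6\end{pmatrix}.
\]
If $B'$ were the first, it would contain $e$, and the odd lattice $C$ would
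embed in $E_8$. It is not the third, since $3$ is not a sum of two squares in
$\QQ_2$. Therefore $B'\cong B$.

The lattice $L$ is obtained by gluing $C$ and $B'$ along an anti-isometry of
their discriminant groups. These groups have order $17$, so there are just two
anti-isometries, and they are exchanged by $-1\in O(B')$. Thus all the pairs
$(L,Y)$ with $T(Y)=T$ are isomorphic. They have the same sign $\eps(L,Y)$, and
so $\Theta_{E_8\oplus\ZZ}[T]\ne0$. By \eqref{e1.1} and Lemma \ref{L3.2},
\[
\frac{\Theta_{\ZZ^9}[T]}{|O(\ZZ^9)|}
=-\frac{\Theta_{E_8\oplus\ZZ}[T]}{|O(E_8\oplus\ZZ)|}\ne0.
\]

For $g>7$ take the matrix $I_{g-7}\oplus T$. Any $g-7$ orthonormal vectors in
$\ZZ^{g+2}$ have complement $\ZZ^9$, and splitting them off does not change
$\eps$. So $\Theta_{\ZZ^{g+2}}[I_{g-7}\oplus T]$ is a positive multiple of
$\Theta_{\ZZ^9}[T]$.
\end{proof}

\end{document}
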